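\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}
\newcommand{\eps}{\epsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\sech}{\operatorname{sech}}
\def\norm#1{\|#1\|}
\def\bra#1{\langle#1\rangle}

\begin{document}
\title[Soliton resolution for the Kawahara equation]{Soliton resolution for the Kawahara equation on the half-line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of small finite-energy solutions to the initial-boundary value problem (IBVP) for the Kawahara equation $\pt u+\px^3u-\px^5u+\px(u^2)=0$ on the right half-line. Every such solution is asymptotic, uniformly in space and in $\dot H^1\cap\dot H^2$, to a finite or infinite sum of decoupled solitary waves. No spatial decay, genericity or closeness to a multi-soliton is assumed. Outside a boundary layer, the same holds for all $H^2$-bounded solutions of small amplitude, whatever their boundary values. The main tools are a coercive energy flux and a one-sided Liouville theorem.
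\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We study the large-time dynamics of real solutions to the Kawahara equation\footnote{By scaling, this covers $\pt u+au\px u+b\px^3u-\px^5u=0$ for all $a\ne0$ and $b>0$.}
\begin{equation}\label{K}
\pt u+\px^3u-\px^5u+\px(u^2)=0,
\end{equation}
a model for magneto-acoustic waves and for long capillary-gravity waves \cite{Kaw,HS}. On $\R$ it conserves the mass and the energy
\[M[u]=\int u^2\,dx,\qquad E[u]=\int\Big(\frac12u_x^2+\frac12u_{xx}^2-\frac13u^3\Big)dx,\]
but it is not completely integrable. For small $c>0$ it has positive solitary waves $Q_c(x-ct)$, see \cite{AT} and Lemma \ref{lem:Q}, with $\norm{Q_c}_{L^\infty}\sim c$ and $\norm{Q_c}_{H^2}\sim c^{3/4}$. Smallness of the data therefore does not lead to scattering. It does not even bound the number of solitary waves that a solution may contain. The \emph{soliton resolution conjecture} (see \cite{TaoWhy}) predicts that these waves eventually separate and that everything else disperses.

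\subsection{Results on $\R$}
The Cauchy problem for the Kawahara equation is locally well-posed in $H^s(\R)$ for $s\ge-2$ and globally well-posed for $s\ge-\frac{38}{21}$, see \cite{CG,Kato1,Kato2}. Orbital stability of the slow solitary waves was proved in \cite{KM}.

Soliton resolution is known for localized solutions of the KdV equation, by inverse scattering \cite{ES}; the solitons emitted by a step were found in \cite{Kh}. Without integrability, it has been proved for energy-critical wave equations under symmetry \cite{DKM,JL}. For generalized KdV equations, Pego and Weinstein \cite{PW}, Martel and Merle \cite{MM1,MM2}, and Martel, Merle and Tsai \cite{MMT} proved asymptotic stability near one soliton or near a well-separated train. Non-dispersive solutions are classified in \cite{LM,Fr}. Local decay in $|x|\lesssim t^{1/2-}$ for KdV and its perturbations is proved in \cite{MP,Mu} under a uniform $L^1$ bound.

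\subsection{The model on the half-line and main results}
Our main object is the IBVP
\begin{equation}\label{IBVP}
\begin{cases}
\pt u+\px^3u-\px^5u+\px(u^2)=0,&(t,x)\in\R^+\times\R^+,\\
u(0,x)=u_0(x),&x\in\R^+,\\
u(t,0)=f(t),\quad u_x(t,0)=g(t),&t\in\R^+.
\end{cases}
\end{equation}
Cavalcante and Kwak \cite{CK} constructed local solutions for $s>-\frac74$, writing the equation without its third-order term. Kuvshinov and Faminskii \cite{KF} proved global well-posedness in $H^k(\R^+)$, $k\ge2$. For KdV on the half-line, stability and asymptotic stability of one soliton placed far from the boundary are due to Cavalcante and Mu\~noz \cite{CM1,CM2}. We know of no earlier description of general solutions to the undamped Kawahara equation as $t\to\infty$, on the line or on the half-line.

Linear waves of \eqref{K} travel to the left and solitary waves travel to the right. One thus expects the boundary to absorb the radiation and leave only solitary waves. We prove this for all small data. Let $\mathcal B$ be the space with norm $\norm f_{\mathcal B}=\sum_{n\ge0}\norm f_{H^1(n,n+1)}$, its elements being continuous on $[0,\infty)$.

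\begin{theorem}\label{thm1}
There is $\delta_1>0$ with the following property. Assume that $u_0(0)=f(0)$, $u_0'(0)=g(0)$ and
\[\norm{u_0}_{H^2(\R^+)}+\norm f_{\mathcal B}+\norm g_{\mathcal B}\le\delta_1,\]
and let $u$ be the solution of \eqref{IBVP}. Then there are $J\in\{0,1,\dots,\infty\}$, speeds $c_1\ge c_2\ge\dots>0$ and $C^1$ functions $x_j$, $j\le J$, with
\begin{equation}\label{param}
\sum_jc_j^{3/2}<\infty,\qquad x_j'(t)\to c_j,\qquad x_j(t)-x_{j+1}(t)\to\infty,
\end{equation}
and a nondecreasing integer-valued function $J(t)\to J$, such that
\[r(t,x)=u(t,x)-\sum_{j\le J(t)}Q_{c_j}(x-x_j(t))\]
satisfies
\begin{gather}
\lim_{t\to\infty}\norm{r(t)}_{L^2(\beta t,\infty)}=0\quad\text{for every }\beta>0,\label{res1}\\
\lim_{t\to\infty}\Big(\norm{r(t)}_{L^\infty(\R^+)}+\norm{\px r(t)}_{H^1(\R^+)}\Big)=0.\label{res2}
\end{gather}
\end{theorem}

Most of the proof uses neither the boundary conditions nor the smallness of the mass and the energy.

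\begin{theorem}\label{thm2}
There is $\delta_0>0$ with the following property. Let $u\in C([0,\infty);H^2(\R^+))$ solve \eqref{K} in the sense of distributions for $x>0$, and assume that
\[\sup_{t\ge0}\norm{u(t)}_{H^2(\R^+)}<\infty,\qquad\limsup_{t\to\infty}\norm{u(t)}_{L^\infty(\R^+)}<\delta_0.\]
Then there are $J$, $c_j$, $x_j$, $J(t)$ as above such that \eqref{param} and \eqref{res1} hold, and
\begin{equation}\label{res3}
\lim_{R\to\infty}\limsup_{t\to\infty}\Big(\norm{r(t)}_{L^\infty(R,\infty)}+\norm{\px r(t)}_{H^1(R,\infty)}\Big)=0.
\end{equation}
If $u$ is the restriction of a solution on $\R$ which satisfies the same assumptions on $\R$, then \eqref{res2} holds.
\end{theorem}

\begin{remark}
In Theorem \ref{thm1}, $E[u(t)]\to\sum_jE[Q_{c_j}]$. If $f=g=0$, the energy is nonincreasing, so data of negative energy produce at least one solitary wave. Theorem \ref{thm2} allows persistent boundary forcing. It also applies to all small data in $H^2(\R)$, by the conservation laws.
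\end{remark}

\begin{remark}
The third-order term is essential. Without it the equation is scale invariant, small solutions are equivalent to large ones, and we prove nothing in that case. We do not treat the left half-line. Nor do we exclude that some mass of vanishing amplitude and gradient stays in the region $0<x<o(t)$.
\end{remark}

A small solution is close to a KdV solution only for a limited time, and it may contain an enormous number of interacting waves. We therefore look only at its right edge, and we remove the solitary waves one at a time. There are three ingredients.

First, the energy flux is coercive up to a total derivative, although the nonlinearity is focusing (Lemma \ref{lem:point}). Control of a solution to the right of a point then gives control to its left (Lemma \ref{lem:univ}). This is a focusing counterpart of the sign used by Tao \cite{TaoTwo} for defocusing KdV equations.

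Second, at the largest scale at which the edge advances, rescaled solutions converge to KdV solutions that grow at most polynomially on the left. The edge of such a solution moves at least as fast as its Lax operator dictates, and equality forces a soliton (Section \ref{sec:kdv}).

Third, whatever lies behind the leading solitary wave can only accelerate it (Section \ref{sec:lead}). Since its speed is already maximal, it survives forever.

The almost monotonicity of the mass and the reduction to a Liouville theorem are ideas of Martel and Merle \cite{MM1,MM2}, and they rest on Kato's local smoothing identity \cite{TK}. The Miura map is used as in Merle--Vega \cite{MV} and Buckmaster--Koch \cite{BK}. The linear decay estimate is quoted from \cite{PW}. The choice of a maximal scale and the interior bound imitate point-picking and Keller--Osserman arguments from parabolic theory.

\subsection{Organization of the paper}
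Section \ref{sec:pre} contains notation, the solitary waves and the inductive setting. Section \ref{sec:energy} gives the energy estimates, and Section \ref{sec:kdv} the rigidity results for KdV. In Sections \ref{sec:lead} and \ref{sec:extract} we extract one solitary wave. Theorems \ref{thm2} and \ref{thm1} are proved in Sections \ref{sec:pf2} and \ref{sec:pf1}.

\section{Preliminaries}\label{sec:pre}
We write $\bra{\cdot,\cdot}$ and $\norm\cdot$ for the product and norm of $L^2(\R)$. The letters $C$ and $\lambda$ denote large and small positive constants which may change from line to line. Differential inequalities in time are meant in integrated form.

\subsection{Scaling}
For $0<V\le1$, the function $u^V(t,x)=V^{-1}u(V^{-3/2}t,V^{-1/2}x)$ is called $u$ \emph{at scale $V$}. It solves
\begin{equation}\label{Ke}
\pt u+\px^3u-\eps\px^5u+\px(u^2)=0
\end{equation}
with $\eps=V$. The supremum of $\eps|u|$ does not depend on the scale. For \eqref{Ke} we set
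\[e=\tfrac12u_x^2+\tfrac\eps2u_{xx}^2-\tfrac13u^3,\qquad\varrho=u^2+u_x^2+\eps u_{xx}^2,\qquad N(u;a)=\sup_{y\ge0}\,(1+y)^2\int_{a+y}^\infty\varrho\,dx.\]
The Sobolev inequality and a dyadic summation give, for $y\ge0$,
\begin{equation}\label{tail}
(1+y)|u(a+y)|+(1+y)^{1/2}\norm u_{W^{1,1}(a+y,\infty)}\le CN(u;a)^{1/2}.
\end{equation}
Passing from the scale $V$ to the scale $LV$, $L\ge1$, we have
\begin{equation}\label{Nscale}
L^{-5/2}N(u;a)\le N(u^L;\sqrt La)\le L^{-1/2}N(u;a).
\end{equation}

\subsection{Solitary waves}
\begin{lemma}\label{lem:Q}
There is $c_0>0$ such that for $0\le\eps\le c_0$ the equation $\eps\Phi''''-\Phi''+\Phi=\Phi^2$ has an even solution $\Phi_\eps$, with $\Phi_0=\frac32\sech^2(x/2)$ and the following properties. Let $\mu$ be the least positive root of $\eps\mu^4-\mu^2+1$. Uniformly in $\eps$,
\[\Phi_\eps\sim e^{-\mu|x|},\qquad|\Phi_\eps^{(k)}|\lesssim\Phi_\eps\quad(k\le8),\qquad\Phi_\eps'\gtrsim\Phi_\eps\quad\text{for }x\le-C.\]
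In the space $X$ of even functions with $\cosh(9x/10)\Phi\in H^{10}$, the map $\eps\mapsto\Phi_\eps$ is continuous, it is $C^1$ for $\eps>0$, and $\eps\partial_\eps\Phi_\eps\to0$ as $\eps\to0$.
\end{lemma}
\begin{proof}
Write the equation as $\Phi=\mathcal G_\eps*\Phi^2$, where $\widehat{\mathcal G_\eps}=(1+\xi^2+\eps\xi^4)^{-1}$. On the strip $|\operatorname{Im}\xi|\le\frac9{10}$ this symbol and its $\eps$-derivative are uniformly bounded. The operator $\Phi\mapsto\Phi-2\mathcal G_0*(\Phi_0\Phi)$ is a compact perturbation of the identity on $X$. It is injective, because the kernel of $-\px^2+1-2\Phi_0$ is spanned by the odd function $\Phi_0'$. The implicit function theorem gives $\Phi_\eps$. If $\mu_1>\mu$ is the other positive root, then
\[\mathcal G_\eps=(1-4\eps)^{-1/2}\Big(\frac{e^{-\mu|x|}}{2\mu}-\frac{e^{-\mu_1|x|}}{2\mu_1}\Big)\sim e^{-\mu|x|}.\]
The pointwise statements follow, since $\Phi_\eps^2$ and its derivatives are $O(e^{-9|x|/5})$.
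\end{proof}
The solitary waves of \eqref{Ke} are $Q_{c,\eps}(x)=c\,\Phi_{\eps c}(\sqrt c\,x)$, $\eps c\le c_0$. We omit $\eps$ when the scale is clear, and we set $\Lambda=\partial_cQ_c$. We take $c_0$ so small that $\eps\mu^2\le\frac1{10}$ in the lemma.

\subsection{Decompositions and limit solutions}\label{sec:dec}
Let $u$ be as in Theorem \ref{thm2}, with $\limsup\norm{u(t)}_{L^\infty}<\delta$. Fix a smooth $\chi_0:\R\to[0,1]$ which is $0$ for $x\le\frac12$ and $1$ for $x\ge1$. Then $\chi_0u$ solves \eqref{K} on $\R$ with a right-hand side $F_0$ that is supported in $0\le x\le1$ and bounded in $H^{-2}$.

\begin{definition}\label{def:dec}
A \emph{decomposition of order $j\ge1$} is a splitting, for all large $t$,
\[\chi_0u=W+v,\qquad W=\sum_{i=1}^jQ_{c_i(t)}(x-x_i(t)),\]
with the following properties. The functions $c_i(t),x_i(t)$ are $C^1$, $c_i(t)\to c_i\in(0,c_0)$, $x_i'\to c_i$ and $x_i-x_{i+1}\to\infty$. The \emph{remainder} $v$ solves
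\begin{equation}\label{veq}
\pt v+\px^3v-\px^5v+\px(v^2)=F+F_0,\qquad F=G-2\px(Wv),
\end{equation}
where $h(t)=\int(Wv^2+G^2/W)\,dx$ is integrable at infinity and
\begin{equation}\label{vsmall}
\norm{G(t)}+\norm{v(t)}_{L^2(x_j(t)-R,\infty)}\to0\qquad\text{for every }R.
\end{equation}
The decomposition of order $0$ is $v=\chi_0u$, $W=G=h=0$.
\end{definition}

A remainder is bounded in $H^2$ and uniformly continuous in $(t,x)$. It satisfies $\norm{Wv}\to0$, and $|v|\le3\delta$ for large $t$. We write $C_v$ for constants that may depend on the decomposition and on the scale. Since $|W_x|\le C_vW$,
\begin{equation}\label{vF}
\Big|\int\phi vF\Big|\le C_v\norm\phi_{W^{1,\infty}}h.
\end{equation}

We call a sequence $v_m\in L^2$ \emph{tight} if $\lim_{y\to\infty}\limsup_m\int_y^\infty v_m^2=0$. Let $\Omega$ be the set of locally uniform limits
\[U(t,x)=\lim_{m\to\infty}v(t_m+t,z_m+x),\qquad t_m\to\infty,\quad z_m\to\infty,\]
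for which $v(t_m,z_m+\cdot)$ is tight. Each $U\in\Omega$ is a uniformly continuous solution of \eqref{K} on $\R^2$, bounded in $H^2(\R)$, with $|U|\le3\delta$. The set $\Omega$ is invariant under translations in space and time. Indeed, for a cutoff $\phi$ which vanishes on $x\le1$ and varies on a length $\ell\ge1$, \eqref{vF} and the identity \eqref{massid} below give $|\frac d{dt}\int\phi v^2|\le C_v(\ell^{-1}+h)$. Hence tightness at the times $t_m$ implies tightness at the times $t_m+t$. We write $\Omega^V$ for $\Omega$ at scale $V$.

\section{Energy estimates}\label{sec:energy}
In this section $0<\eps\le1$, and $u_k=\px^ku$ for $k\ge1$.

\subsection{The energy flux}
\begin{lemma}\label{lem:point}
Let $\Gamma=u_1\big(3u^2+\frac43us-\frac53s^2\big)$, where $s=|u_1|^{2/3}$. Then
\[3u_2^2-8uu_1^2+u^4+\px\Gamma\ge\lambda\big(u_2^2+|u_1|^{8/3}+u^4\big).\]
\end{lemma}
\begin{proof}
We have $\px\Gamma=\gamma u_2+6us^3+\frac43s^4$ with $\gamma=3u^2+\frac{20}9us-\frac{35}9s^2$. The left-hand side therefore equals $3(u_2+\gamma/6)^2+P/972$, where
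\begin{align*}
P&=243u^4-1080u^3s+1490u^2s^2-544us^3+71s^4\\
&=3(9u^2-20us+4s^2)^2+s^2(74u^2-64us+23s^2).
\end{align*}
Since $64^2<4\cdot74\cdot23$, the form $P$ is positive definite.
\end{proof}

Fix a smooth even $\zeta:\R\to[0,1]$, equal to $1$ on $[-1,1]$, supported in $[-2,2]$ and nondecreasing on $\R^-$. Put $\chi(x)=\int_{-\infty}^x\zeta^{16}$. For the weight $\phi=\chi((x-y)/\ell)$ we abbreviate $\zeta=\zeta((x-y)/\ell)$, so that $\phi'=\zeta^{16}/\ell$. Let
\[\D=\eps^2u_4^2+\eps u_3^2+u_2^2+|u_1|^{8/3}+u^4.\]

\begin{lemma}\label{lem:flux}
There is $\delta_*>0$ with the following property. Let $\ell\ge1$. Let $u$ be a solution of \eqref{Ke}, bounded in $H^2$, on an open half-line containing the support of $\phi$, and let $\eps|u|\le\delta_*$. Then
\begin{align}
\frac d{dt}\int\phi u^2&\le\frac1\ell\int\zeta^{16}\Big(\frac43u^3-u_1^2-\eps u_2^2\Big)+\frac C{\ell^3}\int\zeta^8u^2,\label{mass}\\
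\frac d{dt}\int\phi e&\le-\frac\lambda\ell\int\zeta^{16}\D+\frac C{\ell^5}\int\zeta^8u^2,\label{en}\\
\frac d{dt}\int\phi e&\le-\frac\lambda\ell\int\zeta^{16}\D+\frac C{\ell^8}.\label{en2}
\end{align}
The last estimate remains valid if $y$ and $\ell$ depend on $t$, provided that $|y'|+|\ell'|\le\ell^{-2}$ and $\ell$ is large.
\end{lemma}
\begin{proof}
We first take $u$ smooth. Fix $n\in\{2,4\}$ and let $A_k=\ell^{2(k-n)}\int\zeta^{16+2(k-n)}(\px^ku)^2$. Integration by parts gives $A_k\lesssim A_{k-1}^{1/2}(A_{k+1}^{1/2}+A_k^{1/2})$ for $0<k<n$. Hence
\begin{equation}\label{interp}
A_k\le\iota A_n+C_\iota A_0\qquad(0<k<n,\ \iota>0).
\end{equation}
The estimate \eqref{mass} follows from \eqref{interp} and
\begin{equation}\label{massid}
\frac d{dt}\int\phi u^2=\int\phi'\Big(\frac43u^3-3u_1^2-5\eps u_2^2\Big)+\int\phi'''(u^2+5\eps u_1^2)-\eps\int\phi^{(5)}u^2.
\end{equation}

Next put $w=\eps u_4-u_2-u^2$. Then $u_t=w_x$ and $e_t=\px\mathcal J$, where
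\begin{align}
\mathcal J&=\tfrac12w^2+(u_1-\eps u_3)w_x+\eps u_2w_{xx}\label{J}\\
&=\tfrac12w(5\eps u_4-3u_2-u^2)+\px\big((u_1-3\eps u_3)w\big)+\eps\px^2(u_2w).\notag
\end{align}
Expanding the product,
\begin{gather*}
w(5\eps u_4-3u_2-u^2)=5\eps^2u_4^2+8\eps u_3^2+(3u_2^2-8uu_1^2+u^4)-12\eps uu_2^2+\px B,\\
B=-8\eps u_2u_3+4u^2u_1-6\eps u^2u_3+12\eps uu_1u_2-4\eps u_1^3.
\end{gather*}
By Lemma \ref{lem:point}, this is at least $\lambda\D+\px(B-\Gamma)$ if $\delta_*$ is small. In $\frac d{dt}\int\phi e=-\int\phi'\mathcal J$ we move the total derivatives onto $\phi$. We use
\[|w|\lesssim\D^{1/2},\qquad|\Gamma|+|B+4\eps u_1^3|\lesssim(|u_1|+\eps|u_3|)\D^{1/2},\]
and $\int\phi''u_1^3=-\int(2\phi''uu_1u_2+\phi'''uu_1^2)$. The result is
\[\frac d{dt}\int\phi e\le-\frac\lambda\ell\int\zeta^{16}\D+\frac C{\ell^3}\int\zeta^{14}(u_1^2+\eps^2u_3^2)+\frac{C\eps^2}{\ell^5}\int\zeta^{12}u_2^2.\]
Now \eqref{interp} gives \eqref{en}, and Young's inequality gives \eqref{en2}. A moving weight adds $\int\phi_te\le C\ell^{-3}\int\zeta^{16}(\D^{3/4}+\D)$, which is absorbed in the same way.

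In general, apply the above to a spatial mollification of $u$. It solves \eqref{Ke} with an error $\px r$, where $r$ is the difference between the square of the mollification and the mollification of the square. As $H^2\subset W^{1,\infty}$, Friedrichs' lemma shows that $r\to0$ in $H^3$ for each $t$, boundedly. We conclude by Fatou's lemma.
\end{proof}

\subsection{Barriers}
Let $\theta>0$ be the small absolute constant fixed in the next lemma. A \emph{barrier of slope $c$} for a function $u$ is a segment $x=x_0+c(t-t_0)$, $t_0\le t\le t_1$, such that $|u|\le\theta$ on the segment and to its right.

\begin{lemma}\label{lem:bar}
There are absolute constants $\theta\le1$ and $\ell_*\ge1$ with the following property. Let $u$ be as in Lemma \ref{lem:flux}, and let $x=t/2$, $-S\le t\le0$, be a barrier lying in the domain of $u$. Then, for $y\ge0$,
\begin{equation}\label{bar}
\int_{y+2\ell_*}^\infty\varrho(0)\,dx\le C\int_0^\infty\min\big(1,e^{(x-y-S/4)/\ell_*}\big)\varrho\big(-S,x-\tfrac S2\big)dx+Ce^{-y/\ell_*}.
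\end{equation}
For a remainder $v$ at any scale, and a barrier to the right of the support of $F_0$, the same holds with $v^2$ in place of $\varrho$ and with the additional term $C_v\int h\,dt$.
\end{lemma}
\begin{proof}
To the right of the barrier, $u^2+e\sim\varrho$. For $z\ge t/2+2\ell$ put $I(t,z)=\int\chi((x-z)/\ell)(u^2+e)\,dx$. By \eqref{mass} and \eqref{en},
\[\pt I\le\frac{C(\theta+\ell^{-2})}\ell\int_{|x-z|\le2\ell}u^2,\qquad\partial_zI\le-\frac1{2\ell}\int_{|x-z|\le\ell}u^2.\]
Let $k(t,z)=e^{-|z-y-t/4|/\ell}$ and $\mathcal I(t)=\int_{t/2+2\ell}^\infty kI\,dz$. The endpoint terms in $\mathcal I'$ add up to $-kI/4\le0$. Hence
\[\mathcal I'\le\int_{t/2+2\ell}^\infty k\Big(\pt I+\frac14\partial_zI\Big)dz\le C(\theta+\ell^{-2})\int_{t/2}^\infty ku^2\,dx-\lambda\int_{t/2+2\ell}^\infty ku^2\,dx.\]
For small $\theta$ and large $\ell=\ell_*$, this is at most $Ce^{-(y-t/4)/\ell_*}$. Integration over $[-S,0]$ gives \eqref{bar}. For $v$, use only the mass, together with \eqref{vF}.
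\end{proof}

The next definition depends on a parameter $T\ge2$, which is chosen in Section \ref{sec:extract}.

\begin{definition}
A point is \emph{protected} for $U\in\Omega^V$ if it is the end of a barrier of slope $\frac12$ and duration at least $T$, whose initial point $(t_0,x_0)$ satisfies $N(U(t_0);x_0)\le1$.
\end{definition}

Any point to the right of a protected point is protected. So is any point on a barrier of slope at least $\frac12$ that starts from a protected point. By Lemma \ref{lem:bar} there is an absolute constant $A$ such that
\begin{equation}\label{prot}
(t_1,x_1)\text{ protected}\quad\Longrightarrow\quad N(U(t);x_1+2\ell_*)\le A\quad\text{for }t_1-T\le t\le t_1.
\end{equation}

\begin{lemma}\label{lem:long}
Let $c>\frac12$. Suppose that a remainder $v$ at scale $V$ has barriers of slope $c$ from $(s_m,z_m)$ to $(t_m,z_m')$. Assume that $s_m$, $z_m$ and $t_m-s_m$ tend to infinity and that $v(s_m,z_m+\cdot)$ is tight. Then a subsequence of $v(t_m+t,z_m'+x)$ converges to some $U\in\Omega^V$, and every point $(t,ct)$, $t\le0$, is protected for $U$.
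\end{lemma}
\begin{proof}
Fix $t\le0$ and apply Lemma \ref{lem:bar} on the segment of slope $\frac12$ that starts at time $s_m$ and ends at $(t_m+t,z_m'+ct)$. The initial term and $\int h$ tend to zero. Thus the sequence is tight, and a limit $U$ satisfies
\[\int_{ct+y}^\infty U(t)^2\le Ce^{-y/\ell_*},\qquad t\le0,\quad y\ge2\ell_*.\]
Integrating \eqref{mass} over $[t-1,t]$ gives the same exponential bound for the integral of $\varrho$ over $[t-1,t]\times[ct+y,\infty)$, for large $y$. Hence there is $a$ such that every unit interval of $\R^-$ contains a time $t'$ with $N(U(t');ct'+a)\le1$. The line of slope $\frac12$ through $(t,ct)$ is a barrier up to time $t$. It passes to the right of $(t',ct'+a)$ when $t'$ is sufficiently negative.
\end{proof}

\subsection{A universal bound}
\begin{lemma}\label{lem:univ}
Let $u$ solve \eqref{Ke} on $[-1,1]\times\R$, be bounded in $H^2(\R)$, and satisfy $\eps|u|\le\delta_*$. If $\int_0^\infty\varrho(t)\le A$ for $|t|\le1$, then
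\begin{equation}\label{univ}
\int_{-\ell}^\infty\varrho(0)\le C(A)\,\ell^{15}\qquad\text{for all }\ell\ge1.
\end{equation}
\end{lemma}
\begin{proof}
Let $\phi=\chi(x/\ell)$, $Y=-\int\phi e$ and $D=\int\zeta^{16}\D$. For $x\le0$ we have $\phi\le2\zeta^{16}$. Integration by parts gives
\[\eps\int\zeta^{16}u_2^2\lesssim\int\zeta^{15}|u_1|(\eps|u_3|+|u_2|)\lesssim\int(\zeta^{16}\D)^{7/8}.\]
Since also $u_1^2+|u|^3\lesssim\D^{3/4}$, we obtain $|Y|\le C\ell+C\ell^{1/8}D^{7/8}$. By \eqref{en2}, $Y'\ge\lambda D/\ell-C$. Therefore
\[Y'\ge\lambda\ell^{-8/7}|Y|^{8/7}\qquad\text{whenever }|Y|\ge C\ell.\]
A value $Y\ge C\ell^8$ would force blow-up within time $\frac12$, and a value $Y\le-C\ell^8$ would do so backward in time. Hence $|Y|\le C\ell^8$ for $|t|\le\frac12$, and $\int_{-1/2}^{1/2}D\,dt\le C\ell^9$.

This holds for every $\ell$. So the time average of $\int\phi u^2$ over $[-\frac12,0]$ and the time integral of the positive terms in \eqref{mass} are $O(\ell^9)$. Thus $m:=\int_{-2\ell}^\infty u(0)^2\le C\ell^9$. As $\sqrt\phi$ is Lipschitz, the Gagliardo--Nirenberg inequality gives $\int\phi|u|^3\le\frac12\int\phi u_1^2+C(1+m)^{5/3}$ at $t=0$. Together with the bound on $Y(0)$, this proves \eqref{univ}.
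\end{proof}

\section{Rigidity for the KdV equation}\label{sec:kdv}
By a \emph{KdV solution} we mean a continuous distributional solution $U$ of \eqref{Ke} with $\eps=0$, on $I\times\R$, such that $N(U(t);a)$ is locally bounded in $t$ for every $a$.

Such solutions arise as follows. Let $U_n\in\Omega_n^{V_n}$ with $V_n\to0$. Suppose that, for each $t_0\in I$, one has $N(U_n(t);a)\le A$ for $|t-t_0|\le1$ and all large $n$, where $a$ is locally bounded in $t_0$. By Lemma \ref{lem:univ} and the equation, a subsequence converges locally uniformly to a KdV solution. The limit inherits the bounds on $N$ and \eqref{univ}. Families of KdV solutions that obey these bounds uniformly are compact in the same sense.

Put $q=-U/3$, so that $q_t+q_{xxx}=6qq_x$, and define
\[\cc(U(t))=-4\inf\Big\{\int(\varphi_x^2+q(t)\varphi^2):\varphi\in C_c^\infty(\R),\ \norm\varphi=1\Big\}.\]
This quantity is translation invariant, and lower semicontinuous under locally uniform convergence. Moreover $\cc(Q_{c,0})=c$, with ground state $Q_{c,0}^{1/2}$.

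\subsection{The Jost solution}
For $\kappa>0$ let $\psi=e^{-\kappa(x-4\kappa^2t)}\vartheta$, where
\begin{equation}\label{jost}
\vartheta(t,x)=1+\int_x^\infty\frac{1-e^{-2\kappa(x'-x)}}{2\kappa}\,q\vartheta(t,x')\,dx'.
\end{equation}
By \eqref{tail}, $\psi$ is well defined, and $\psi,\psi_x$ are continuous in $(t,x)$. It solves $\psi_{xx}=(q+\kappa^2)\psi$.

If $\psi(t)>0$, then $\cc(U(t))\le4\kappa^2$, as one sees by writing $\varphi=\psi\tilde\varphi$. Conversely, if $\cc(U(t))\le4\kappa^2$, then $\psi(t)>0$. Otherwise $\psi$, cut off to the left of a zero, would minimize the quadratic form without solving its Euler--Lagrange equation. Finally,
\begin{equation}\label{lax}
\psi_t=(2q-4\kappa^2)\psi_x-q_x\psi.
\end{equation}
To justify this, mollify $q$ in $x$. The mollified function solves KdV with an error $R$ that tends to zero in $L^1(a,\infty)$ for each $a$ and $t$, boundedly. For the corresponding Jost solution, the difference $\varphi$ of the two sides of \eqref{lax} solves $\varphi_{xx}-(q+\kappa^2)\varphi=R\psi$ and is $o(e^{-\kappa x})$ at $+\infty$. The Volterra equation shows that $\varphi\to0$.

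\begin{lemma}\label{lem:speed}
Let $U$ be a KdV solution for $t\ge0$, and let $c>0$. If $\sup_{t\ge0}N(U(t);a+ct)<\infty$ for some $a$, then $\cc(U(0))\le c$.
\end{lemma}
\begin{proof}
Suppose that $c<4\kappa^2<\cc(U(0))$. Let $X(t)\in[-\infty,\infty)$ be the largest zero of $\psi(t)$. It is continuous because zeros are simple, and $X(0)>-\infty$. By \eqref{lax}, the function $\Psi=\int_x^\infty\psi^2$ satisfies
\begin{equation}\label{Psi}
\Psi_t=-4\psi_x^2+(2q+8\kappa^2)\psi^2.
\end{equation}
Where $\psi\ne0$, this reads
\begin{equation}\label{schw}
\Psi_t+\Psi_{xxx}+6\kappa^2\Psi_x=\frac32\frac{\Psi_{xx}^2}{\Psi_x}.
\end{equation}
This is the Schwarzian form of KdV, and it is invariant under M\"obius transformations of $\Psi$ (cf. \cite{We}).

Put $\tilde\Psi(t,x)=\Psi(t,\max(x,X(t)))$ and $H=\tilde\Psi/(1+\tilde\Psi)$. Locally, $\psi_t\in L^\infty_tL^2_x$ and $\psi\in L^\infty_tC^1_x$. So $\psi$, and hence $X$, is H\"older continuous of order $\frac23$ in $t$. Since $\Psi_x$ vanishes to second order at $X$, it follows that $\tilde\Psi_t=\Psi_t(t,\max(x,X(t)))$. Also $H_{xx}$ is locally Lipschitz in $x$. For $x>X(t)$, $H$ solves \eqref{schw} and $H_x<0$. For $x<X(t)$, $H_x=0$, and $H_t\le0$ by \eqref{Psi}. Therefore
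\[H_t+H_{xxx}+6\kappa^2H_x\le0,\qquad0\le H\le1.\]
Testing against $R^{-1}\zeta((x+R^2)/R)$ and letting $R\to\infty$, we find $H(t,-\infty)\le H(0,-\infty)<1$. Thus $\int_{X(t)}^\infty\psi^2$ is bounded for $t\ge0$.

On the other hand, \eqref{tail} and \eqref{jost} give $a'$ such that $\vartheta\ge\frac12$ for $x\ge ct+a'$ and all $t\ge0$. The integral is then at least $\lambda e^{2\kappa(4\kappa^2-c)t}$, a contradiction.
\end{proof}

\subsection{A one-sided Liouville theorem}
\begin{proposition}\label{prop:liou}
Let $c>0$, and let $U$ be a KdV solution for $t\le0$ with $U(0)\not\equiv0$. Assume that, for some $a$ and $A$, all $t\le0$ and all $\ell\ge1$,
\[N(U(t);ct+a)\le A,\qquad\int_{ct-\ell}^\infty(U^2+U_x^2)\le A\ell^{15},\qquad\cc(U(t))\le c.\]
Then there are $t_k\to-\infty$ and $y_*\in\R$ such that $U(t_k,ct_k+\cdot)\to Q_{c,0}(\cdot-y_*)$ locally uniformly.
\end{proposition}
\begin{proof}
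By scaling we may take $c=4$. Let $\kappa=1$, $y=x-4t$ and $p=1+\psi_x/\psi=\vartheta_x/\vartheta$, which is defined because $\psi>0$. Then $p\in L^\infty_tH^2_{\rm loc}$ and, by \eqref{lax},
\[q=p_x+p^2-2p,\qquad p_t+p_{xxx}=(2p^3-6p^2)_x.\]
By \eqref{jost} and \eqref{tail}, $|p|\le C/y$ for large $y$. A global solution of the Riccati equation obeys $|p(x)|\le C(1+\sup_{|x'-x|\le1}|q|)^{1/2}$, so $p$ grows at most polynomially as $y\to-\infty$. Both bounds are uniform in $t$. For the weights used below,
\begin{equation}\label{pid}
\frac d{dt}\int\phi p^2=\int(\phi_t+\phi_{xxx})p^2+\int\phi_x(8p^3-3p^4-3p_x^2).
\end{equation}

We first improve the decay on the right. Fix $t_1\le0$ and $y_0\ge0$. Take $\phi(t,-\infty)=0$ and $\phi_x=\omega^2$, with $\omega=\sech\frac32(y-y_0-t_1+t)$. Since $\omega(1/\omega)_{xx}=\frac94$ and $\phi_t=-3\phi_x$, the right-hand side of \eqref{pid} equals
\[-3\int(\omega p)_x^2-\frac34\int\omega^2p^2+\int\omega^2(8p^3-3p^4).\]
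We have $8|p|\le\frac12$ for $y\ge C$, and $8p^3-3p^4\le16$ everywhere. So the last integral is at most $\frac12\int\omega^2p^2+Ce^{-3(y_0+t_1-t)}$. Also $\int\phi p^2\to0$ as $t\to-\infty$. Integrating over $(-\infty,t_1]$, we get
\[\int_{y\ge y_0}p(t_1)^2+\int_{t_1-1}^{t_1}\int_{|y-y_0|\le1}p_x^2\le Ce^{-3y_0}.\]

This justifies the choice $\phi=e^{2y}$ in \eqref{pid}. Then $\phi_t+\phi_{xxx}=0$, and completing the square gives
\begin{equation}\label{mono}
\frac d{dt}\int e^{2y}p^2=-6\int e^{2y}(p_x+2p-p^2)^2.
\end{equation}
The quantity $\int e^{2y}p^2$ is bounded, has uniformly small tails, and is positive at $t=0$. It therefore has a positive limit as $t\to-\infty$, and the right-hand side of \eqref{mono} tends to zero along some $t_k\to-\infty$. Along a subsequence, $p$ and $q$ converge locally uniformly in $y$. The limit of $p$ is a global solution of $p'=p^2-2p$ with $0<\int e^{2y}p^2<\infty$. Hence it equals $1-\tanh(y-y_*)$, and the limit of $-3q$ is $6\sech^2(y-y_*)$.
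\end{proof}

\section{The leading solitary wave}\label{sec:lead}
Fix $c_*>0$. We use two norms that discount what lies on the left:
\[\norm\eta_*=\sup_y\min\big(1,e^{\sqrt{c_*}y/16}\big)|\eta(y)|,\qquad\norm\eta_{**}^2=\int\min\big(1,e^{\sqrt{c_*}y}\big)\eta^2\,dy.\]
Let $v$ be the remainder of a decomposition of order $j$, at a small scale $V$. As long as a translate of $v(t)$ is close to $Q_{c_*}$ in $\norm\cdot_*$, the implicit function theorem gives $C^1$ functions $c(t)$ and $\xi(t)$ such that
\begin{equation}\label{mod}
v(t,x)=Q_{c(t)}(y)+\eta(t,y),\qquad y=x-\xi(t),\qquad\bra{\eta,Q_c}=\bra{\eta,Q_c'}=0.
\end{equation}

\begin{proposition}\label{prop:lead}
There are $\nu_0,C>0$, depending only on $c_*$, with the following property. Let $V,\nu\le\nu_0$. Suppose that \eqref{mod} holds on $[t_0,t_1)$, with $|c-c_*|\le\nu$ and $\norm\eta_*\le\nu$. Then on this interval
\begin{equation}\label{lead}
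c(t)\ge c(t_0)-C\norm{\eta(t_0)}_{**}^2-o(1),\qquad|\xi'(t)-c_*|\le C\nu+o(1).
\end{equation}
Here $o(1)\to0$ as $t_0,\xi(t_0)\to\infty$, for fixed $v$ and $V$, uniformly in $t$ and $t_1$. If $t_1=\infty$ and $t_0,\xi(t_0)$ are large, then adding $Q_{c(t)}(x-\xi(t))$ to $W$ gives a decomposition of order $j+1$.
\end{proposition}

By a further scaling we assume $c_*=4$. Let $\alpha=\frac98$, and write $Q_0$, $\Lambda_0$ for $Q_c$, $\Lambda$ at $c=4$, $\eps=0$.

\subsection{The linear estimate}
Let $A_0=\partial_y(-\partial_y^2+4-2Q_0)$, and let $\mathcal A=e^{\alpha y}A_0e^{-\alpha y}$ act on $L^2$ with domain $H^3$. Since $0<\alpha<\sqrt{4/3}$, the following result of Pego and Weinstein \cite[Sections 3 and 4]{PW} applies. The operator $\mathcal A$ generates a $C_0$ semigroup. Its generalized kernel is spanned by $e^{\alpha y}Q_0'$ and $e^{\alpha y}\Lambda_0$, and that of $\mathcal A^*$ by $e^{-\alpha y}Q_0$ and $e^{-\alpha y}\int_{-\infty}^y\Lambda_0$. If $\Pi$ is the complementary spectral projection, then $\norm{e^{t\mathcal A}\Pi}\le Ce^{-\lambda t}$ for $t\ge0$.

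Set $\mathcal O(z)=\bra{z,e^{-\alpha y}Q_0}^2+\bra{z,e^{-\alpha y}Q_0'}^2$.

\begin{lemma}\label{lem:K}
For every small $\iota>0$ there is a symmetric operator $K$ with kernel in $C_c^\infty(\R^2)$ such that $\norm{(I+K)e^{\alpha y}Q_0'}\le\iota$ and
\[\bra{(I+K)z,\mathcal Az}\le-\lambda\norm z_{H^1}^2+C\mathcal O(z),\qquad\bra{(I+K)z,z}\ge\lambda\norm z^2-C\mathcal O(z).\]
The constants $\lambda$ and $C$ do not depend on $\iota$.
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{Aform}
\bra{z,\mathcal Az}=-3\alpha\norm{z_y}^2-\alpha(4-\alpha^2)\norm z^2+\int(2\alpha Q_0-Q_0')z^2.
\end{equation}
The last form is compact on $H^1$. So \eqref{Aform} is at most $-2\norm z_{H^1}^2+\sum_k\bra{z,g_k}^2$ for finitely many $g_k\in C_c^\infty$. Define a symmetric operator $\mathcal S$ by
\[\bra{\mathcal Sz,z}=\norm{\Pi z}^2+2\sum_k\int_0^\tau\bra{e^{t\mathcal A}\Pi z,g_k}^2\,dt.\]
Then $\mathcal Se^{\alpha y}Q_0'=0$ and, for large $\tau$,
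\[\bra{\mathcal Sz,\mathcal Az}\le-2\norm{\Pi z}_{H^1}^2+\sum_k\bra{e^{\tau\mathcal A}\Pi z,g_k}^2\le-\norm{\Pi z}_{H^1}^2.\]
Since $\bra{\Lambda_0,Q_0}>0$, we have $\norm z_{H^s}^2\lesssim\norm{\Pi z}_{H^s}^2+\mathcal O(z)$ for $s=0,1$. The functions $\Pi^*e^{t\mathcal A^*}g_k$ are continuous from $[0,\tau]$ to $H^3$. Hence $\mathcal S-I$ is a limit, in the norm of operators from $L^2$ to $H^3$, of symmetric operators with kernels in $C_c^\infty$. Take $K$ sufficiently close to $\mathcal S-I$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lead}}
Write $Q=Q_{c(t)}$, $\mathsf m=\xi'-c$, $\mathcal L=\eps\partial_y^4-\partial_y^2+c-2Q$ and $P=\int Q\eta^2$. For small $\nu_0$, the decay rate of $Q$ lies in $[\frac{15}8,\frac{17}8]$. Moreover $Q$, $\Lambda$ and the derivatives we use are close to their values at $c=4$, $\eps=0$ in the norm $\sup e^{7|y|/4}|\cdot|$.

\textbf{Step 1: modulation.} The equation for $\eta$ is
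\begin{equation}\label{eta}
\eta_t=\partial_y(\mathcal L\eta-\eta^2)+\mathsf m(Q'+\eta_y)-c'\Lambda+F+F_0.
\end{equation}
Differentiating the orthogonality conditions and using $\mathcal LQ'=0$, we get
\begin{align}
c'\bra{\Lambda,Q-\eta}&=\int Q'\eta^2+\bra{F+F_0,Q},\label{cdot}\\
\mathsf m\big(\norm{Q'}^2-\bra{\eta,Q''}\big)&=\bra{\mathcal L\eta-\eta^2,Q''}-c'\bra{\eta,\Lambda'}-\bra{F+F_0,Q'}.\label{mdot}
\end{align}
The forcing terms here are at most $C_v(\norm G+\norm{Wv}+e^{-\xi})$. By continuity, $\xi$ is increasing and the second part of \eqref{lead} holds. In particular $3\le\xi'\le5$.

\textbf{Step 2: the forcing.} Put $\ff=C_v(h+\int WQ^2+e^{-\xi})$. We claim that $\int_{t_0}^{t_1}\ff=o(1)$.

Let $Q_i$ be one of the waves in $W$, with decay rate $\mu_i(t)$. If $\lim\mu_i\le3$, then
\[\int Q_iQ^2\le C_ve^{-\mu_i|x_i-\xi|}\le C_v\int Q_iv^2\le C_vh,\]
because $v\ge1$ near $\xi$. If $\lim\mu_i>3$, then $c_i\ge\frac9{10}\mu_i^2>8$, so $x_i-\xi$ grows at rate at least $1$. Its initial value tends to infinity, by \eqref{vsmall} and $v(t_0,\xi(t_0))\ge1$. The claim follows, as $\int Q_iQ^2\le C_ve^{-(x_i-\xi)}$.

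Using $v=Q+\eta$ and integrating by parts as in \eqref{vF}, we see that $\ff$ bounds the pairing of $F+F_0$ with $Q$, $Q'$, and with the functions $\phi\eta$ and $\omega Kz$ defined next.

\textbf{Step 3: the functional.} We choose $\iota$ and $K$ first, then a large $R$ such that the kernel of $K$ is supported in $(-R,R)^2$, and then $\nu_0$. Let $l(y)$ be smooth and nonincreasing, equal to $\alpha$ for $y\le R$ and to $-\frac12$ for $y\ge2R$, with $|l'|\le C/R$. Define
\begin{gather*}
\omega(y)=\exp\int_0^yl,\qquad\phi(y)=2\alpha\int_{-\infty}^y\omega^2,\qquad z=\omega\eta,\\
\mathcal F=\frac12\int\phi\eta^2+\frac12\bra{Kz,z}.
\end{gather*}
The weight $\phi$ is bounded and $\phi\ge\omega^2$. We have $\phi=\omega^2=e^{2\alpha y}$ for $y\le R$, and $\phi\le Ce^{y-R}\omega^2$ for $y\ge R$. Also $\omega\ge\min(e^{\alpha y},e^{-y/2})$.

By \eqref{mod}, $\mathcal O(z)\le\iota\norm z^2$ for large $R$ and small $\nu_0$. So $0\le\mathcal F\le C_R\norm\eta_{**}^2$. Moreover $\norm z\le C_R\nu$.

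Since $Q'\gtrsim Q$ for $y\le-C$, and $Q\lesssim\omega^2$ for $y\ge-C$, the equations \eqref{cdot} and \eqref{mdot} give
\begin{equation}\label{modest}
c'\ge\lambda P-C\norm z^2-\ff,\qquad|c'|\le CP+\ff,\qquad|\mathsf m|\le C\norm z+CP+\ff,
\end{equation}
with constants independent of $K$ and $R$. The first inequality expresses that everything on the left pushes the wave forward.

We now compute $\mathcal F'$ from \eqref{eta}. The principal part is
\[\int\phi\eta A_0\eta=-3\alpha\norm{z_y}^2-\alpha\int(4-l^2+l')z^2+\int(\phi'Q_0-\phi Q_0')\eta^2.\]
By \eqref{Aform} this is at most $\bra{z,\mathcal Az}+CR^{-1}\norm z^2$. Adding the contribution of $K$ and using Lemma \ref{lem:K}, we obtain at most $-\lambda\norm z_{H^1}^2$. The remaining terms are as follows.
\begin{itemize}
\item The terms $\eps\partial_y^5\eta$, $(c-4+\mathsf m)\eta_y$ and $-2((Q-Q_0)\eta)_y$ contribute at most a small multiple of $\norm z_{H^1}^2$. For the first one we use \eqref{massid}, in which the second derivatives have the favorable sign.
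\item The term $\mathsf mQ'$ contributes $\mathsf m\bra{z,\phi Q'/\omega+K\omega Q'}$. The second entry has norm at most $2\iota$, by Lemma \ref{lem:K} and the bound $\phi/\omega\le Ce^{13y/8}$ for $y\ge R$.
\item The term $c'\Lambda$ contributes at most $C_R\nu(P+\ff)$.
\item The quadratic term contributes $\frac23\int\phi'\eta^3$ and, through $K$, at most $C_R\nu\norm z^2$. As $2\alpha-\frac18=\frac{17}8$, we have $\int\phi'|\eta|^3\le C\nu(\norm z^2+P)$.
\end{itemize}
Altogether $\mathcal F'\le-\lambda\norm z_{H^1}^2+(C\iota\norm z+C_R\nu)P+C_R\ff$, and $\norm z\le C_R\nu$. Combining this with \eqref{modest}, for a large $C_1$ and small $\nu_0$ we find
\begin{equation}\label{lyap}
(c-C_1\mathcal F)'\ge\lambda P+\norm z^2-C_R\ff.
\end{equation}
This proves \eqref{lead}.

\textbf{Step 4: the new decomposition.} Let $t_1=\infty$. By \eqref{lyap}, $P$ and $\norm z^2$ are integrable in time. As $P$ is uniformly continuous, $P\to0$. By \eqref{cdot}, \eqref{mdot} and \eqref{modest}, $c(t)$ converges, while $c'$ and $\mathsf m$ are square integrable and tend to zero. If $j\ge1$, then $x_j-\xi\to\infty$ by \eqref{vsmall}.

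For $\nu_0\le\theta/2$ and large $a$, we have $|v|\le\theta$ to the right of $\xi(t)+a$. Lemma \ref{lem:bar} then shows that $v(t,\xi(t)+\cdot)$ is tight as $t\to\infty$. So $\eta\to0$ in $L^2(-R',\infty)$ for every $R'$. Finally, $v-Q$ solves \eqref{veq} with $W$ and $G$ replaced by
\[W+Q\qquad\text{and}\qquad G-2(WQ)_x+\mathsf mQ'-c'\Lambda.\]
The new function $h$ is bounded by $C_v(\ff+P+\mathsf m^2+c'^2)$, and the new $G$ tends to zero in $L^2$. \qed

\section{Extraction of a solitary wave}\label{sec:extract}
\begin{proposition}\label{prop:extract}
There is $\delta_0>0$ with the following property. Let $u$ be as in Theorem \ref{thm2}, and let $v$ be the remainder of a decomposition of order $j$. If $\limsup_{t\to\infty}\norm{v(t)}_{L^2(\beta t,\infty)}>0$ for some $\beta>0$, then the decomposition extends to one of order $j+1$ with $c_{j+1}\ge\beta/8$.
\end{proposition}

\subsection{The maximal scale}
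Let $v$ and $\beta$ be as in the proposition, with $\delta$ small. For $c\ge1$, we say that $\mathcal E(V,c)$ holds if there is $U\in\Omega^V$ such that
\begin{itemize}
\item $(-T,-cT)$ is protected,
\item the segment from $(-T,-cT)$ to the origin is a barrier, and
\item $|U(0,0)|=\theta$.
\end{itemize}
By considering a first point of contact and translating it to the origin, we obtain the following principle.
\begin{quote}
$(*)$ If $\mathcal E(V,c)$ fails, then for $U\in\Omega^V$ every barrier of slope $c$ and duration at least $T$ that starts from a protected point remains a barrier for all later times.
\end{quote}
Let $V^*$ be the supremum of the $V\le1$ for which $\mathcal E(V,1)$ holds.

\begin{lemma}\label{lem:scale}
For every $T$ we have $\beta/2\le V^*\le3\delta/\theta$. There are absolute constants $L$ and $a_1$ with the following property. Let $V^*/2<V\le V^*$ and $U\in\Omega^V$, and let the origin be protected. Then $|U|<\theta$ on and to the right of the half-line
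\begin{equation}\label{fwd}
x=Lt+T+a_1,\qquad t\ge0.
\end{equation}
In particular, all points of this half-line are protected.
\end{lemma}
\begin{proof}
The upper bound follows from $|U|\le3\delta/V$. For the lower bound, view $v$ at the scale $V=\min(1,\beta/2)$. No line $x=a+t$ is a barrier for all large times, since Lemma \ref{lem:bar} would then give $\norm{v(t)}_{L^2(2t,\infty)}\to0$. Take $s_m=m$, and take $z_m\ge m$ so large that $\int_{z_m}^\infty v(s_m)^2\le1/m$ and that the line of slope $1$ from $(s_m,z_m)$ is a barrier up to time $2m$. Follow it to the last time $t_m$ up to which it is a barrier, and shift it to the right so that $|v|=\theta$ at its end. Lemma \ref{lem:long} gives $\mathcal E(V,1)$. In particular $V<1$, so $V=\beta/2$.

Now let $L=\max(4,A^2)$ and $t_0=-2TL^{-3/2}\ge-T$. For small $\delta$ we have $V^*<LV\le1$. Consider the line $x=2\ell_*+L(t-t_0)$. At the scale $LV$ it has slope $1$, and its part with $t_0\le t\le0$ is a barrier of duration $2T$. By \eqref{prot} and \eqref{Nscale}, $N\le1$ at its initial point, so its midpoint is protected at that scale. By $(*)$ it is a barrier at that scale for all later times. Using \eqref{prot} and \eqref{Nscale} again, we get $N(U(t);Lt+T+4\ell_*)\le L^{5/2}A$ at the scale $V$, for $t\ge0$. The claim follows from \eqref{tail}.
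\end{proof}

We take $T\ge\max(2,a_1)$ from now on. Applying the lemma at $(-T,-cT)$ shows that $\mathcal E(V,c)$ implies $c\le L+2$ when $V^*/2<V\le V^*$.

\subsection{Proof of Proposition \ref{prop:extract}}
Suppose that the proposition fails. Then there are counterexamples $(v_n,\beta_n)$ with $\delta_n\to0$, and with limit sets $\Omega_n$. For each $T$ choose $V_n\in(V_n^*/2,V_n^*]$ such that $\mathcal E(V_n,1)$ holds. Then $\beta_n/4\le V_n\to0$. We work at the scale $V_n$.

Let $\mathcal K$ be the set of locally uniform limits on $[-1,\infty)\times\R$, along arbitrary subsequences, of solutions $U_n\in\Omega_n^{V_n}$ for which the origin is protected. By \eqref{prot}, Lemma \ref{lem:scale} and Lemma \ref{lem:univ}, every such sequence has a convergent subsequence, and the limit is a KdV solution. Put
\[c_*=\sup_{U\in\mathcal K}\cc(U(0)).\]
By \eqref{fwd}, \eqref{prot} and Lemma \ref{lem:speed}, $c_*\le L$.

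\textbf{Step 1: $c_*\ge\frac45$ for some $T$.} Suppose not. For each $T$ let $\gamma_n$ be the largest number of the form $1+k/T$, $k\ge0$ an integer, for which $\mathcal E(V_n,\gamma_n)$ holds. Let $U_n$ be a corresponding solution. By $(*)$, the half-line of slope $\gamma_n+1/T$ from $(-T,-\gamma_nT)$ is a barrier. So $(t,\gamma_nt+2)$ is protected for $-T\le t\le2$.

The resulting bounds \eqref{prot} and \eqref{univ} are uniform in $n$ \emph{and in $T$} for $-T+1\le t\le1$. Let $n\to\infty$ and then $T\to\infty$, along subsequences. We obtain a KdV solution on $t\le0$ with $|U(0,0)|=\theta$. It satisfies the first two bounds of Proposition \ref{prop:liou} for some $c\in[1,L+2]$, and $\cc(U(t))\le\frac45$ for all $t\le0$. That proposition and lower semicontinuity give $c=\cc(Q_{c,0})\le\frac45$, which is false.

We fix such a $T$ for the rest of the proof.

\textbf{Step 2: a soliton of speed $c_*$ appears.} Let $\frac34<c<c_*$. Choose $U=\lim U_n\in\mathcal K$ with $\cc(U(0))>c$. For $a>T+a_1$, the half-line $x=a+ct$, $t\ge0$, can be a barrier for only finitely many of the $U_n$. Otherwise \eqref{prot} would pass to the limit and contradict Lemma \ref{lem:speed}. By \eqref{fwd}, the first contact occurs at a time $\tau\ge(a-T-a_1)/L$. Translating the point of contact to the origin, we get elements of $\Omega_n^{V_n}$ for which $(t,ct)$ is protected for $-\tau\le t\le0$, and whose modulus at the origin is $\theta$.

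Let $c\to c_*$ and $a\to\infty$ along a diagonal sequence. The limit $\tilde U$ is a KdV solution with $\tilde U(0,0)\ne0$, and its translates $\tilde U(t+\cdot,c_*t+\cdot)$, $t\le0$, belong to $\mathcal K$. Proposition \ref{prop:liou} therefore applies with $c=c_*$. After a second diagonal extraction we have $U_n\in\Omega_n^{V_n}$, with the origin protected, such that $U_n(0)\to Q_{c_*,0}(\cdot-y_*)$ locally uniformly. By \eqref{prot} on the right and \eqref{univ} on the left, the convergence also holds in $\norm\cdot_*$ and $\norm\cdot_{**}$.

\textbf{Step 3: the soliton persists.} Fix $\nu\le\min(\nu_0,\theta/2)$ so small that $c_*-(C+1)\nu>\frac34$, with $\nu_0,C$ from Proposition \ref{prop:lead}. Fix $a_2>|y_*|+1$ such that $Q_c(y)\le\theta/2$ for $y\ge a_2$ and $|c-c_*|\le\nu$.

Let $n$ be large, and write $U_n=\lim_mv_n(s_m+\cdot,z_m+\cdot)$. For large $m$, tightness shows that \eqref{mod} holds at the time $s_m$, with
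\[|c-c_*|+|\xi-z_m-y_*|+\norm\eta_*+\norm\eta_{**}\le\sigma_n,\qquad\sigma_n\to0.\]
Let $t_m$ be the first later time at which $\max(|c-c_*|,\norm\eta_*)=\nu$. If $t_m=\infty$ for a large $m$, Proposition \ref{prop:lead} extends the decomposition. In the original variables, the new speed is at least $\frac34V_n\ge\beta_n/8$. This is excluded, so $t_m<\infty$.

On $[s_m,t_m]$ we have $\xi'\ge\frac34$. Hence the segment of slope $\frac34$ that starts at time $s_m$ and ends at $(t_m,\xi(t_m)+a_2)$ is a barrier. Along a subsequence, the translates of $v_n$ by this endpoint converge to some $U_n'\in\Omega_n^{V_n}$ for which the origin is protected. Indeed, if $t_m-s_m\to\infty$, this is Lemma \ref{lem:long}. If $t_m-s_m$ is bounded, then $U_n'$ is a translate of $U_n$, and the limiting barrier starts to the right of the protected point $(0,0)$ of $U_n$.

Now let $n\to\infty$. We obtain $U'\in\mathcal K$ with $U'(0,\cdot-a_2)=Q_{c,0}+\eta$, where
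\begin{equation}\label{exit}
c\ge c_*,\qquad\bra{\eta,Q_{c,0}}=0,\qquad\max(c-c_*,\norm\eta_*)=\nu.
\end{equation}
The first relation comes from \eqref{lead}. The last one survives the limit in $m$ by tightness and boundedness, and the limit in $n$ by \eqref{prot} and \eqref{univ}.

Put $\varphi=Q_{c,0}^{1/2}$. It is an admissible test function, since $\eta$ grows at most polynomially. By the orthogonality in \eqref{exit},
\[\int\Big(\varphi_x^2-\frac13(Q_{c,0}+\eta)\varphi^2\Big)=-\frac c4\int\varphi^2.\]
Thus $c\le\cc(U'(0))\le c_*$. So $c=c_*$ and $\varphi$ is a minimizer. Its Euler--Lagrange equation gives $\eta\varphi=0$. This contradicts \eqref{exit}. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:pf2}
We take $\delta_0\le\min(\theta,\delta_*)/3$ as in Proposition \ref{prop:extract} and work at scale $1$, for large times. Constants may now depend on $u$.

\textbf{Step 1: the solitary waves.} Start from the decomposition of order $0$. Given one of order $j$, let $\beta_j$ be the supremum of those $\beta>0$ for which its remainder does not tend to zero in $L^2(\beta t,\infty)$. If there is no such $\beta$, stop and set $J=j$. Otherwise extend the decomposition, with $c_{j+1}\ge\beta_j/16$.

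By \eqref{vsmall}, $\sum_j\norm{Q_{c_j}}^2\le\sup_tM[u(t)]$. This gives \eqref{param}, and $\beta_j\to0$ if $J=\infty$. The speeds are ordered because the positions are. Let $J(t)$ increase so slowly that $\Sigma(t)=\sum_{j\le J(t)}Q_{c_j}(\cdot-x_j(t))$ satisfies, for every $k\ge0$,
\[\limsup_{t\to\infty}\Big\|\Sigma(t)-\sum_{j\le k}Q_{c_j}(\cdot-x_j(t))\Big\|_{H^3}^2\lesssim\sum_{j>k}c_j^{3/2}.\]
Then \eqref{res1} follows. Moreover $E[\Sigma(t)]\to E_\infty:=\sum_jE[Q_{c_j}]$, and $\limsup_t\norm{\Sigma(t)}_{H^2(-\infty,\beta t)}\to0$ as $\beta\to0$.

\textbf{Step 2: good times.} Apply \eqref{en2} with $y=3\ell$ on $[\tau,2\tau]$, and sum over dyadic $\ell$ between $R/4$ and $B\tau$. For each $B>0$ and large $R$, $\tau$, we get
\[\frac1\tau\int_\tau^{2\tau}\int_R^{B\tau}\D\lesssim B+R^{-7}.\]
Fix a small $\beta$ and a large $R$. For large $\tau$ there is then a \emph{good time} $s\in[\tau,2\tau]$ at which
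\[\int_R^{10\beta s}\D\lesssim\beta+R^{-7},\qquad\int_R^{2s}\D\lesssim1.\]
The first bound, the bound on the mass and interpolation give $\int_R^{10\beta s}|e|\lesssim(\beta+R^{-7})^{1/2}+o(1)$. The second bound controls $\px^3u$, so \eqref{res1} implies $r(s)\to0$ in $H^2(\beta s,2s)$. Since $|u|\le\theta$, Lemma \ref{lem:bar} gives $u(s)\to0$ in $H^2(2s,\infty)$.

Let $\bar\chi=\chi(\infty)$. Let $0\le\phi\le\bar\chi$ vanish for $x\le R$ and equal $\bar\chi$ for $x\ge10\beta s$. We conclude that, at large good times,
\begin{equation}\label{good}
\Big|\int\phi e(s)-\bar\chi E_\infty\Big|\le\varpi,
\end{equation}
where $\varpi=\varpi(\beta,R)>0$ tends to zero as $\beta\to0$ and $R\to\infty$.

\textbf{Step 3: all times.} Put $\ell_0=\varpi^{-1/5}$. Let $t_0$ be large and $R+2\ell_0\le x_0\le\beta t_0$. Choose good times $s_-\in[t_0/4,t_0/2]$ and $s_+\in[2t_0,4t_0]$. We use \eqref{en2} with
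\[\ell(t)=(\ell_0^3+|t-t_0|)^{1/3},\qquad y(t)=x_0+2(\ell(t)-\ell_0).\]
The weight vanishes for $x\le R$, and \eqref{good} applies at $s_\pm$. Since $\int\ell^{-8}dt\lesssim\ell_0^{-5}=\varpi$, integration over $[s_-,t_0]$ and $[t_0,s_+]$ yields
\begin{equation}\label{squeeze}
\Big|\int\phi e(t_0)-\bar\chi E_\infty\Big|+\int_{s_-}^{s_+}\frac1\ell\int\zeta^{16}\D\lesssim\varpi.
\end{equation}
In particular, the integral of $u^4$ over $|t-t_0|\le1$, $|x-x_0|\le1$ is $O(\varpi^{4/5})$. As $u$ is uniformly continuous, $|u(t_0,x_0)|$ is small with $\varpi$, uniformly in $x_0$. On $x\le\beta t_0$ the function $\Sigma$ is small with $\beta$. On $x\ge\beta t_0$ we have $r\to0$ uniformly, by \eqref{res1} and the $H^2$ bound. This proves the $L^\infty$ part of \eqref{res3}.

Next take $x_0$ fixed and large in \eqref{squeeze}, and insert $u=\Sigma+r$. The cross terms tend to zero, because $r$ tends to zero near each solitary wave and the tail of $\Sigma$ is small in $H^2$. Also $\int\phi\,e[\Sigma]\to\bar\chi E_\infty$. Hence
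\[\limsup_{t_0\to\infty}\int\phi\,(r_x^2+r_{xx}^2)\lesssim\varpi+\limsup_{t_0\to\infty}\norm{r(t_0)}_{L^\infty(x_0-2\ell_0,\infty)}.\]
This completes the proof of \eqref{res3}.

\textbf{Step 4: the region near $x=0$.} Let the spatial domain be $\R$ or $\R^+$, and make the following assumption.
\begin{quote}
(H) The estimate \eqref{en2} holds on the whole domain for the weights $\chi(x/\ell(t))$, up to an error whose integral over $[t,t']$ is at most $o(1)$ as $t\to\infty$, uniformly in $t'>t$ and in the weight.
\end{quote}
Taking $\ell=20\beta\tau$, we may then also require that $\int_{|x|\le10\beta s}\D\lesssim\beta$ at good times. So \eqref{good} holds for the weights $\chi(x/\ell(t))$ of Step 3 with $y=0$, and so does \eqref{squeeze}. As before, $u(t)\to0$ uniformly on bounded sets. With \eqref{res3} this gives $r\to0$ in $L^\infty(-R,\infty)$, intersected with the domain, for every $R$. The first term of \eqref{squeeze} then gives \eqref{res2}.

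On $\R$, (H) holds without error by Lemma \ref{lem:flux}. This proves Theorem \ref{thm2}. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec:pf1}
It remains to show that $u$ stays small in $H^2$ and satisfies (H). We use the well-posedness theorem of \cite{KF}: for an integer $k\ge2$ and compatible data in $H^k(\R^+)\times H^{\frac{k+2}5}(0,T)\times H^{\frac{k+1}5}(0,T)$, the problem \eqref{IBVP} has a solution in $C([0,T];H^k(\R^+))$ that depends continuously on the data. We approximate $(u_0,f,g)$ in $H^2\times\mathcal B\times\mathcal B$ by smooth compatible data, and we first estimate the smooth solutions.

Below, $w$, $u_2$ and $u_3$ denote the traces at $x=0$ of the functions in Section \ref{sec:energy}, with $\eps=1$. At the boundary, $w_x=f'$ and $w_{xx}=g'$. By \eqref{J} and the equation,
\[E'=-\tfrac12w^2-(g-u_3)f'-u_2g',\qquad M'=-u_2^2-2fw+2gu_3-g^2-\tfrac23f^3.\]
Put $b=|f|+|g|+|f'|+|g'|$, $\sigma=b+b^2+b|u_3|$ and $Z=M+2E$. Then
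\begin{equation}\label{Z}
Z'\le-\tfrac12(w^2+u_2^2)+C\sigma.
\end{equation}

We repeat the proof of Lemma \ref{lem:flux} on $\R^+$ with $\phi=\chi(x/\ell)$. Here $\phi'(0)=1/\ell$ and the higher derivatives of $\phi$ vanish at $0$. The boundary terms, including those in \eqref{interp}, are bounded by
\[C(w^2+u_2^2+\sigma)+C\ell^{-1}|u_3|(|w|+|u_2|).\]
The trace inequality gives $u_3^2\lesssim\int_0^1\D$. So, as long as $|u|\le\delta_*$,
\begin{equation}\label{enb}
\frac d{dt}\int_0^\infty\phi e\le-\frac\lambda\ell\int_0^\infty\zeta^{16}\D+\frac C{\ell^8}+C(w^2+u_2^2+\sigma).
\end{equation}
This also holds for the time-dependent $\ell$ allowed in Lemma \ref{lem:flux}.

Fix $\delta'>0$ so small that $\norm u_{H^2}\le\delta'$ implies $|u|\le\delta_0/2$ and $Z\sim\norm u_{H^2}^2$. Suppose that $\norm u_{H^2}\le\delta'$ and $\int(w^2+u_2^2)\,dt\le1$ on a time interval starting at $0$. Then \eqref{enb} with $\ell=1$ and the trace inequality show that $\int u_3^2\,dt\le C$ on each subinterval of length at most one. Hence
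\[\int_t^{t'}\sigma\le Cb^*(t),\qquad b^*(t)=\sum_{n\ge t-1}\norm b_{L^2(n,n+1)}\le C\delta_1.\]
By \eqref{Z}, $\norm u_{H^2}^2+\int(w^2+u_2^2)\,dt\le C\delta_1$. For small $\delta_1$ this improves both assumptions, so they hold for all time. Moreover,
\[0\le\int_t^{t'}(w^2+u_2^2+\sigma)\le2\big(Z(t)-Z(t')\big)+Cb^*(t).\]

We insert this bound into the integrated form of \eqref{enb} and pass to the limit in the approximation. The solution $u$ then satisfies the assumptions of Theorem \ref{thm2}. Its quantity $Z(t)$ is nonnegative and obeys $Z(t')\le Z(t)+Cb^*(t)$ for $t'>t$, with $b^*(t)\to0$. So $Z(t)$ converges, and (H) holds. Step 4 of Section \ref{sec:pf2} gives \eqref{res2}. \qed

\end{document}
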